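# Random walk on balls in hyperbolic 3-manifold groups and time-changed Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a cocompact lattice in $\mathrm{PSL}_2(\mathbb C)$ with an arbitrary finite generating set, and let $B_n$ be the ball of radius $n$ in its Cayley graph. We show that simple random walk on $B_n$, sped up by a factor of order $|B_n|/n$, converges to Brownian motion on the sphere at infinity, time-changed by a Patterson–Sullivan measure of the word metric. The convergence holds along each residue class of $n$ modulo a fixed integer, and from every sequence of starting points which converges to a point of the sphere. The time constant is given explicitly by the logarithmic energy of harmonic measure. We also obtain the asymptotics of each low eigenvalue of $B_n$.

Boundary processes for reflected random walk were previously constructed for hyperbolic groups of conformal dimension less than two, where they are jump processes. Our groups have the critical conformal dimension two, at which that construction degenerates.

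## 1 Introduction

### 1.1 Background

Random walk on a non-elementary hyperbolic group escapes to the boundary at linear speed. If the walk is confined to a large ball, it spends almost all of its time near the edge of the ball. It is natural to ask what motion along the boundary remains as the radius tends to infinity.

For trees, Kigami [Kig10] showed that the walk induces a jump process on the space of ends. Mathieu and Tokushige [MT18] constructed a reflecting walk and its boundary jump process for all hyperbolic groups of conformal dimension less than two, using the Besov spaces of Bourdon and Pajot [BP03]. Gwynne and Sung [GS25] constructed random walk reflected at infinity on general graphs. These constructions distinguish boundary points by means of harmonic functions of finite Dirichlet energy.

For the fundamental group of a closed hyperbolic 3-manifold, the boundary is a 2-sphere of conformal dimension two, and every harmonic function of finite energy is constant. The known links between the Cayley graph and analysis on this sphere hold up to multiplicative constants. Cannon and Swenson [CS98] obtained such estimates for combinatorial moduli, and Bonk and Saksman [BS18] for Sobolev norms on hyperbolic fillings. Hume, Mackay and Tessera [HMT20] proved that a subgraph with $m$ vertices has spectral gap $O(m^{-1}\log m)$, a bound recently applied to recurrence and cover times by Benjamini [Ben26]. Estimates of this kind are stable under quasi-isometries, so they cannot distinguish Brownian motion from its quasiconformal images.

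In this paper we find the scaling limit in this critical case, for every lattice and every generating set. The jumps disappear. The limit follows the paths of Brownian motion on the round sphere, and the generating set affects only its clock. To our knowledge, neither the existence of a limit nor the sharp asymptotics of the spectral gap was known for any of these groups.

The limit is a time change of the same type as Liouville Brownian motion [Ber15, GRV16]. Chen and Yu [CY26] approximate such processes by random walks built from the given speed measure. Here the walk is given, and the conformal structure and the speed measure both have to be found.

### 1.2 Setup

**The group.** Let $\Gamma\subset\mathrm{PSL}_2(\mathbb C)$ be discrete and cocompact, and let $\mathrm{vol}$ be the volume of $\Gamma\backslash\mathbb H^3$. We view $\mathbb H^3$ as the unit ball in $\mathbb R^3$, with boundary sphere $\mathbb S$. After conjugating $\Gamma$, we may assume that the center $o$ has trivial stabilizer. We identify $g\in\Gamma$ with the point $go$. Then $\overline\Gamma=\Gamma\cup\mathbb S$ is a compact subset of $\mathbb R^3$.

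Fix a finite symmetric generating set $\mathcal S$ not containing the identity $e$, and write $|g|$ for word length. There is a constant $\ell\in(0,\infty)$ such that for Lebesgue-a.e. $\xi\in\mathbb S$,
$$\frac{|g|}{d_{\mathbb H}(o,g)}\to\ell\quad\text{as $g\to\xi$ within bounded hyperbolic distance of the ray $[o,\xi)$};\tag{1.1}$$
see Lemma 4.2.

Simple random walk on the whole Cayley graph converges a.s. to a point of $\mathbb S$. For the walk started from $e$, the law $\nu$ of this point is the **harmonic measure**. It has no atoms [Kai00].

**The walk on a ball.** Let $B_n$ be the subgraph of the Cayley graph induced by $\{g:|g|\le n\}$, and let $N_n$ be its number of edges. Let $X^n$ be simple random walk on $B_n$, with transition operator $P_n$ and stationary probability measure $\pi_n$.

**Lemma 1.1.** *There is an integer $p\ge1$ such that $\pi_n$ converges weakly on $\overline\Gamma$ along each residue class of $n$ modulo $p$. Each limit is a doubling probability measure on $\mathbb S$.*

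We fix one residue class and call the corresponding limit $\mu$. Limits involving $\pi_n$ or $X^n$ are taken along this class.

**Time-changed Brownian motion.** Let $W$ be Brownian motion on $\mathbb S$, with generator $\frac12\Delta$. Let $\mathsf A$ be its positive continuous additive functional with Revuz measure $\mu$ relative to area [FOT11]. We define
$$Y_t:=W_{\mathsf A^{-1}(t)}.$$
From every starting point, $\mathsf A$ is strictly increasing and $Y$ is continuous (Lemma 2.3).

**The time scale.** Write $\mathcal D(F,\Phi)=\int_{\mathbb S}\nabla F\cdot\nabla\Phi$ and $\mathcal D(F)=\mathcal D(F,F)$. For a signed measure $m$ on $\mathbb S$ of total mass zero, let
$$\|m\|_{-1}:=\sup\Big\{\int\Phi\,dm:\ \Phi\in C^\infty(\mathbb S),\ \mathcal D(\Phi)\le1\Big\}.$$
Thus $2\pi\|m\|_{-1}^2$ is the logarithmic energy of $m$. We set
$$\sigma:=\frac{\pi}{\ell\,\mathrm{vol}}\sum_{s\in\mathcal S}\|s_*\nu-\nu\|_{-1}^2,\qquad a_n:=\frac{N_n}{\sigma n}.\tag{1.2}$$
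We show in Section 4 that $0<\sigma<\infty$.

### 1.3 Main results

**Theorem 1.2.** *Let $x_n\in B_n$ converge to $\xi\in\mathbb S$, and start $X^n$ from $x_n$. Then $(X^n_{\lfloor a_nt\rfloor})_{t\ge0}$ converges in law, in the Skorokhod space of paths in $\overline\Gamma$, to the process $Y$ started from $\xi$.*

Let $0=\lambda_{0,n}<\lambda_{1,n}\le\cdots$ be the eigenvalues of $I-P_n$. The eigenvalues of $Y$ are
$$\lambda_j(\mu):=\inf_{\substack{V\subset C^\infty(\mathbb S)\\ \dim V=j+1}}\ \max_{\Phi\in V\setminus\{0\}}\frac{\frac12\mathcal D(\Phi)}{\int\Phi^2\,d\mu}.$$

**Theorem 1.3.** *For each $j\ge1$ we have $a_n\lambda_{j,n}\to\lambda_j(\mu)\in(0,\infty)$. In particular, the spectral gap of $B_n$ is asymptotic to $\sigma\lambda_1(\mu)\,n/N_n$.*

**Remark 1.4.** By (A.1) below, $\mu$ satisfies the same shadow estimates as the Patterson–Sullivan measures of the word metric [Coo93], so it is comparable to each of them. The limit thus involves three boundary measures. Lebesgue measure determines $\ell$, harmonic measure determines the sum in (1.2), and the Patterson–Sullivan measure determines the clock.

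### 1.4 Outline

The Dirichlet integral is scale invariant in two dimensions. For this reason, the harmonic extension of a function $F$ on $\mathbb S$ has energy at most a constant times $\mathcal D(F)$ on each of the $n$ spheres which make up $B_n$. These spheres conduct in parallel, which explains the factor $n$ in (1.2).

In **Section 3** we prove this energy bound. We also show that every function on $B_n$ is close to a harmonic extension, with an error controlled by its energy.

In **Section 4** we average the energies of the $n$ spheres using the ergodicity of the frame flow. The average is isotropic, and we compute it exactly. This is a version, for Dirichlet spaces and word balls, of the asymptotic Schur orthogonality relations studied in [BG19, KY22].

In **Section 5** we deduce Theorem 1.3 and prove that solutions of the Poisson equation on $B_n$ converge uniformly. We use Stampacchia's truncation method [Sta65], with an extra term to account for the vertices near the center of the ball.

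In **Section 6** we prove tightness and identify the limit through its martingale problem. **Appendix A** contains the basic facts about $\mu$ and $Y$.

## 2 Preliminaries

### 2.1 Basic notation

Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $\Gamma$ and $\mathcal S$. We write $a\asymp b$ if $cb\le a\le Cb$.

We write $\|\cdot\|$ for the Euclidean norm on $\mathbb R^3$ and $r(g):=1-\|g\|$. The normalized area measure on $\mathbb S$ is $\omega$, and $H^1$ is the Sobolev space $W^{1,2}(\mathbb S)$.

Let $S_j:=\{g:|g|=j\}$. For a function $f$ on $\Gamma$, set
$$\nabla_sf(g):=f(gs)-f(g),\qquad Pf(g):=\frac1{|\mathcal S|}\sum_{s\in\mathcal S}f(gs),\qquad\|f\|_*:=\sup_{j\ge0}\|f\|_{\ell^2(S_j)}.$$
Each $\nabla_s$ is bounded for $\|\cdot\|_*$. We call $f$ harmonic if $Pf=f$.

Let $E_n(f,f')$ be the sum of $(f(g)-f(h))(f'(g)-f'(h))$ over the unoriented edges $\{g,h\}$ of $B_n$. Let $\mathcal E_n:=E_n/n$, and abbreviate $E_n(f)=E_n(f,f)$, and similarly for $\mathcal E_n$. By (1.2),
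$$\mathcal E_n(f,f')=2\sigma\int a_n(I-P_n)f\cdot f'\,d\pi_n.\tag{2.1}$$

### 2.2 Background on the geometry of $\Gamma$

Since $\Gamma$ is non-amenable, Kesten's theorem [Kes59] says that $P$ has norm $\rho<1$ on $\ell^2(\Gamma)$. By [Coo93], there is $\alpha>0$ such that
$$|B_n|\asymp e^{\alpha n}.\tag{2.2}$$
In particular $\pi_n(g)\asymp e^{-\alpha n}$ for $g\in B_n$.

**Lemma 2.1.**

(a) *For $g\in\Gamma$ and $s\in\mathcal S$, we have $\|gs-g\|\le Cr(g)$, $r(gs)\asymp r(g)$ and $r(g)\le Ce^{-c|g|}$.*

(b) *Each $x\in\overline\Gamma$ is joined to $e$ by a word geodesic. If such a geodesic passes within word distance $L$ of $g$, then $\|x-g\|\le A(L)r(g)$. Conversely, if $\|x-g\|\le Ar(g)$, then every such geodesic passes within word distance $L(A)$ of $g$.*

(c) *At most $C(R)$ points of $S_j$ lie within hyperbolic distance $R$ of any given geodesic line of $\mathbb H^3$.*

*Proof.* The inclusion $\Gamma\to\mathbb H^3$ is a quasi-isometry, which gives (a). By the Morse lemma, a word geodesic is within bounded Hausdorff distance of the hyperbolic geodesic with the same endpoints [BH99, Chapter III.H]. This reduces (b) to the same statement for radial segments of the unit ball, which is elementary.

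A geodesic line lies in a bounded neighborhood of the two word geodesic rays from $e$ to its endpoints. A point of $S_j$ within distance $L$ of one of these rays is within distance $2L$ of its $j$th vertex. This gives (c). ∎

Define the *shadow*
$$O_A(g):=\{\xi\in\mathbb S:\|\xi-g\|\le Ar(g)\}.$$
By (b), we can fix $A_0\ge2$ such that for every $j$ the shadows $O_{A_0}(g)$, $g\in S_j$, cover $\mathbb S$. For fixed $A\ge A_0$, the area of $O_A(g)$ is comparable to $r(g)^2$. Also by (b),
$$g,g'\in S_j,\quad O_A(g)\cap O_A(g')\ne\emptyset\quad\Longrightarrow\quad|g^{-1}g'|\le4L(A).\tag{2.3}$$
So the shadows of the points of $S_j$ have bounded overlap.

Order $\mathcal S$ and represent each $g$ by its lexicographically first shortest word. Deleting the last letter gives the *parent* $g^-$ of $g$. This makes $\Gamma$ a tree. Let $T(h)$ consist of $h$ and its descendants. For a function $f$, let $f_{[k]}$ agree with $f$ on $B_k$ and equal $f(h)$ on $T(h)$ for each $h\in S_k$.

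Besides $\pi_n$, we need a measure which dominates the energy of Lipschitz functions. On $B_n$, set
$$\varepsilon_n(g):=r(g)^2/n,\qquad m_n:=\pi_n+\varepsilon_n.$$

**Lemma 2.2.** *We have $\sum_{g\in\Gamma}r(g)^4<\infty$ and $m_n(T(h))\le Ce^{-c|h|}$. For $f:B_n\to\mathbb R$ and $0\le k\le n$,*
$$\|f-f_{[k]}\|_{L^4(m_n)}\le C\sum_{j=k+1}^ne^{-cj}\Big(\sum_{h\in S_j}(f(h)-f(h^-))^2\Big)^{1/2}.\tag{2.4}$$

*Proof.* The shadows $O_{A_0}(g)$ for $g\in T(h)\cap S_j$ have bounded overlap and lie in $O_C(h)$. Hence
$$\sum_{g\in T(h)\cap S_j}r(g)^2\le Cr(h)^2.$$
With Lemma 2.1(a), this gives the summability of $r^4$ and the bound for $\varepsilon_n(T(h))$. The bound for $\pi_n(T(h))$ follows from (2.2), since $|T(h)\cap B_n|\le|B_{n-|h|}|$.

The function $f_{[j]}-f_{[j-1]}$ equals $f(h)-f(h^-)$ on $T(h)$ for $h\in S_j$, and vanishes elsewhere. So (2.4) follows from Minkowski's inequality and $\|\cdot\|_{\ell^4}\le\|\cdot\|_{\ell^2}$. ∎

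For $F\in C(\mathbb S)$, define the *harmonic extension*
$$u_F(g):=\int F\,d(g_*\nu)\quad(g\in\Gamma),\qquad u_F:=F\ \text{ on }\mathbb S.\tag{2.5}$$
If $g_i\to\xi\in\mathbb S$, then along a subsequence the Möbius maps $g_i$ converge to the constant $\xi$ at all but one point of $\mathbb S$. Since $\nu$ has no atoms, $(g_i)_*\nu\to\delta_\xi$. Thus $u_F$ is continuous on $\overline\Gamma$, and $\nu$ is not $\Gamma$-invariant.

### 2.3 The martingale problem for $Y$

For a bounded Borel function $h$ on $\mathbb S$ with $\mu(h)=0$, let
$$Gh(\xi):=\frac1\pi\int\log\frac1{\|\xi-\zeta\|}\,h(\zeta)\,d\mu(\zeta),$$
so that $\frac12\Delta Gh=-h\mu$ as distributions. The following lemma is proved in Appendix A.

**Lemma 2.3.** *The functions $Gh$ are continuous. Those with $h$ continuous, together with the constants, span a dense subspace of $C(\mathbb S)$. For each $\xi$, the process $Y$ started from $\xi$ is continuous. Its law is the unique law of a càdlàg process in $\mathbb S$ started from $\xi$ for which*
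$$Gh(Y_t)+\int_0^th(Y_s)\,ds\tag{2.6}$$
*is a martingale whenever $h\in C(\mathbb S)$ and $\mu(h)=0$.*

## 3 Harmonic extensions and traces

### 3.1 Energy bound for harmonic extensions

For $F\in H^1$, let $v_F(g):=\int F\,d(g_*\omega)$. This is the hyperbolic Poisson integral of $F$, restricted to $\Gamma$.

**Proposition 3.1.** *For $F\in H^1$, the functions $P^iv_F$ converge pointwise to a harmonic function $u_F$, which agrees with (2.5) if $F$ is continuous. For $i\ge0$, $s\in\mathcal S$ and $n\ge1$,*
$$\|u_F-P^iv_F\|_*\le Ce^{-ci}\mathcal D(F)^{1/2},\qquad\|\nabla_su_F\|_*\le C\mathcal D(F)^{1/2},\tag{3.1}$$
$$\|u_F-u_F(e)\|_{L^4(m_n)}\le C\mathcal D(F)^{1/2}.\tag{3.2}$$
*If $F_n\to0$ weakly in $H^1$, then $u_{F_n}\to0$ pointwise and $\|u_{F_n}\|_{L^4(m_n)}\to0$.*

Here and in Section 4 we also use the upper half-space model, in which $\mathbb S=\mathbb C\cup\{\infty\}$ and $o=(0,1)$. We write $go=(z_g,y_g)$. By conformal invariance $\mathcal D(F)=\int_{\mathbb C}|\nabla F|^2$. The measure $g_*\omega$ has density $\pi^{-1}y_g^2(y_g^2+|z-z_g|^2)^{-2}$ on $\mathbb C$.

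**Lemma 3.2.** *Let $\psi_g$, $g\in\Gamma$, be functions on $\mathbb C$ with*
$$\int\psi_g=0,\qquad|\psi_g(z)|\le y_g^{-2}\big(1+|z-z_g|/y_g\big)^{-7/2}.$$
*Then $\sum_{g\in S_j}\big(\int F\psi_g\big)^2\le C\mathcal D(F)$ for all $j$ and all $F\in H^1$.*

*Proof.* Let $M$ be the uncentered Hardy–Littlewood maximal function of $|\nabla F|$. Let $D_i$ be the disk of radius $2^iy_g$ about $z_g$, and let $F_0$ be the mean of $F$ on $D_0$. By the Poincaré inequality and telescoping, the mean of $|F-F_0|$ on $D_i$ is at most $C2^iy_g\inf_{D_0}M$. Therefore
$$\Big|\int F\psi_g\Big|\le C\sum_{i\ge0}2^{-7i/2}\,4^i\,2^i\,y_g\inf_{D_0}M\le C\Big(\int_{D_0}M^2\Big)^{1/2}.$$
If $z\in D_0$, then $g$ is within distance $1$ of the vertical line over $z$. By Lemma 2.1(c), the disks $D_0$ for $g\in S_j$ have bounded overlap. The maximal inequality in $L^2$ finishes the proof. ∎

*Proof of Proposition 3.1.* We have $\nabla_sv_F(g)=\int F\,d\,g_*(s_*\omega-\omega)$. So Lemma 3.2 gives $\|\nabla_sv_F\|_*\le C\mathcal D(F)^{1/2}$, and the same bound holds for $Pv_F-v_F$.

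The values of $P^if$ on $S_j$ depend only on the values of $f$ on at most $2i+1$ spheres. Hence
$$\|P^if\|_*\le\rho^i\sqrt{2i+1}\,\|f\|_*.$$
Taking $f=Pv_F-v_F$ and summing over $i$ gives the existence of $u_F$ and (3.1). If $F$ is continuous, then $v_F$ extends continuously to $\overline\Gamma$ with boundary values $F$. So $P^iv_F(g)\to\int F\,d(g_*\nu)$ by the definition of $\nu$.

By (2.4) and (3.1),
$$\|u_F-(u_F)_{[k]}\|_{L^4(m_n)}\le Ce^{-ck}\mathcal D(F)^{1/2}.$$
The case $k=0$ is (3.2). Each map $F\mapsto u_F(g)$ is a bounded linear functional on $H^1$, so the last assertion follows by sending $n\to\infty$ and then $k\to\infty$. ∎

### 3.2 Traces and a Sobolev inequality

We now go in the other direction, from functions on $B_n$ to functions on $\mathbb S$.

**Proposition 3.3.** *Let $\theta\in(0,1/4]$, let $n\ge n_0(\theta)$, and let $f:B_n\to\mathbb R$. There are an integer $k\in[(1-2\theta)n,(1-\theta)n]$ and a function $F\in H^1$ such that*
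$$q:=(f-u_F)\mathbf 1_{B_k}\qquad\text{and}\qquad R:=(f-u_F)\mathbf 1_{B_n\setminus B_k}$$
*satisfy*
$$\mathcal D(F)+\|q\|_{\ell^2(S_k)}^2+n^{-1}\|q\|_{\ell^2}^2\le C\theta^{-1}\mathcal E_n(f),\tag{3.3}$$
$$\|q\|_{L^4(\pi_n)}^2+\|R\|_{L^4(m_n)}^2\le C\theta^{-1}e^{-cn}\mathcal E_n(f).\tag{3.4}$$

*Proof. Step 1: interpolating from a sphere of small energy.* Let $L=4L(2A_0)$ and $\operatorname{osc}(g):=\max_{|h|\le L}|f(gh)-f(g)|$. Then $\sum_{g\in B_{n-L}}\operatorname{osc}(g)^2\le CE_n(f)$. So we can choose $k$ in the stated range with
$$\sum_{g\in S_k}\operatorname{osc}(g)^2\le C\theta^{-1}\mathcal E_n(f).$$
For $g\in S_k$, let $\chi_g:\mathbb S\to[0,1]$ be a $C/r(g)$-Lipschitz function which equals $1$ on $O_{A_0}(g)$ and vanishes off $O_{2A_0}(g)$. Set
$$F:=\frac{\sum_{g\in S_k}f(g)\chi_g}{\sum_{g\in S_k}\chi_g}.$$
The denominator is at least $1$. By (2.3) and Lemma 2.1(a),
$$|F-f(g)|+r(g)|\nabla F|\le C\operatorname{osc}(g)\quad\text{on }O_{A_0}(g).\tag{3.5}$$
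These shadows cover $\mathbb S$ and have area comparable to $r(g)^2$. This proves the bound on $\mathcal D(F)$.

*Step 2: the error on $B_k$.* For $g\in S_k$, let $\omega_g$ be $g_*\omega$ conditioned on $O_{A_0}(g)$, a set whose $g_*\omega$-measure is at least $c$. Then
$$q(g)=\Big(f(g)-\int F\,d\omega_g\Big)+\int F\,d(\omega_g-g_*\omega)+\big(v_F(g)-u_F(g)\big).$$
We bound the three terms in $\ell^2(S_k)$ by (3.5), Lemma 3.2 and (3.1), respectively. This gives the bound on $\|q\|_{\ell^2(S_k)}$.

The Dirichlet energy of $q$ on the whole Cayley graph is at most
$$2E_k(f)+2E_k(u_F)+C\|q\|_{\ell^2(S_k)}^2\le C\theta^{-1}n\,\mathcal E_n(f).$$
Since $\rho<1$, the same bound holds for $\|q\|_{\ell^2}^2$. This proves (3.3). Since $\pi_n(g)\le Ce^{-\alpha n}$, it also gives the first part of (3.4).

*Step 3: the error outside $B_k$.* On $B_n\setminus B_k$,
$$R=(f-f_{[k]})+q_{[k]}+\big((u_F)_{[k]}-u_F\big).$$
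Apply (2.4) to the first and third terms, and the bound on $m_n(T(h))$ to the second. Since $k\ge n/2$, we obtain the second part of (3.4). ∎

**Corollary 3.4.** *For large $n$, every $f:B_n\to\mathbb R$ can be written as $f=\pi_n(f)+f'+q$, where*
$$\|f'\|_{L^4(m_n)}+\|q\|_{L^4(\pi_n)}+n^{-1/2}\|q\|_{\ell^2}\le C\mathcal E_n(f)^{1/2}.$$
*In particular,*
$$\|f-\pi_n(f)\|_{L^4(\pi_n)}\le C\mathcal E_n(f)^{1/2}.\tag{3.6}$$

*Proof.* Apply Proposition 3.3 with $\theta=1/4$, and let $f'=u_F+R-\pi_n(f)$. By (3.2)–(3.4), $|\pi_n(f)-u_F(e)|\le C\mathcal E_n(f)^{1/2}$. The same estimates then give the claim. ∎

## 4 Asymptotics of the Dirichlet energy

The purpose of this section is to prove the following proposition. Its uniformity in $F$ will let us apply it to weakly convergent sequences.

**Proposition 4.1.** *We have $0<\sigma<\infty$. For each $\Phi\in H^1$,*
$$\lim_{n\to\infty}\ \sup_{\mathcal D(F)\le1}\big|\mathcal E_n(u_F,u_\Phi)-\sigma\mathcal D(F,\Phi)\big|=0.$$

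### 4.1 An ergodic theorem along vertical lines

Let $\mathsf G=\mathrm{PSL}_2(\mathbb C)$, and let $\mathsf K=\mathrm{PSU}(2)$ be the stabilizer of $o$, with Haar probability measure $d\kappa$. Let $b_{z,y}$ be the map $w\mapsto z+yw$. Every element of $\mathsf G$ is uniquely of the form $b_{z,y}\kappa$ with $z\in\mathbb C$, $y>0$ and $\kappa\in\mathsf K$. In these coordinates, $y^{-3}\,dz\,dy\,d\kappa$ is a Haar measure which gives $\Gamma\backslash\mathsf G$ mass $\mathrm{vol}$. For $g\in\Gamma$, write $g=b_{z_g,y_g}\kappa_g$.

**Lemma 4.2.** *There is a constant $\ell\in(0,\infty)$ for which (1.1) holds. If $\Psi$ is continuous and compactly supported on $\mathsf K\times\mathbb C$, then for a.e. $z\in\mathbb C$,*
$$\frac1n\sum_{g\in B_n,\ y_g\le1}\Psi\Big(\kappa_g,\frac{z-z_g}{y_g}\Big)\longrightarrow\frac1{\ell\,\mathrm{vol}}\iint\Psi(\kappa,w)\,dw\,d\kappa.\tag{4.1}$$

*Proof.* The frame flow $x\mapsto xb_{0,e^{-t}}$ on $\Gamma\backslash\mathsf G$ is ergodic [Moo66].

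For $x\in\mathsf G$, choose $\gamma(x)\in\Gamma$ so that $\gamma(x)^{-1}x$ lies in a fixed bounded Borel fundamental domain. The word distance from $\gamma(x)$ to $\gamma(xb_{0,e^{-t}})$ is a subadditive cocycle over the flow. By Kingman's theorem it is a.e. asymptotic to $\ell t$ for a constant $\ell$, and $0<\ell<\infty$ by quasi-isometry. This property depends only on the endpoint $x(0)$ of the geodesic ray, which proves (1.1).

Call $x\in\mathsf G$ generic if its forward orbit equidistributes in $\Gamma\backslash\mathsf G$. If $b\in\mathsf G$ fixes $0$, then as $t\to\infty$ the conjugate $b_{0,e^{-t}}^{-1}\,b\,b_{0,e^{-t}}$ converges to the map $w\mapsto b'(0)w$, which commutes with the flow. So $xb$ is generic whenever $x$ is. Thus genericity depends only on $x(0)$, and by Birkhoff's theorem $b_{z,1}$ is generic for a.e. $z$.

Choose $\chi\in C_c(\mathbb R)$ with integral $1$, and define
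$$\Theta(b_{w,y}\kappa):=\Psi(\kappa,-w/y)\,\chi(\log y).$$
The function $x\mapsto\sum_{g\in\Gamma}\Theta(x^{-1}g)$ is continuous on $\Gamma\backslash\mathsf G$. By unfolding, its mean is $\mathrm{vol}^{-1}\iint\Psi$. Its value at $b_{z,1}b_{0,e^{-t}}$ is
$$\sum_{g\in\Gamma}\Psi\Big(\kappa_g,\frac{z-z_g}{y_g}\Big)\chi(t+\log y_g).$$
Only points $g$ within bounded distance of the vertical line over $z$ contribute, and boundedly many of them have $\log y_g$ in any unit interval. Integrating over $t\in[0,T]$ gives, for a.e. $z$,
$$\frac1T\sum_{e^{-T}\le y_g\le1}\Psi\Big(\kappa_g,\frac{z-z_g}{y_g}\Big)\longrightarrow\frac1{\mathrm{vol}}\iint\Psi.$$
By (1.1), this sum with $T=n/\ell$ differs from the sum in (4.1) by $o(n)$ terms. ∎

### 4.2 Proof of Proposition 4.1

**Lemma 4.3.** *Let $m$ be a signed measure of total mass zero with a continuous density with respect to $\omega$, and let $\Phi\in H^1$. Uniformly over $F$ with $\mathcal D(F)\le1$,*
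$$\frac1n\sum_{g\in B_n}\int F\,d(g_*m)\int\Phi\,d(g_*m)\longrightarrow\frac{2\pi\|m\|_{-1}^2}{\ell\,\mathrm{vol}}\,\mathcal D(F,\Phi).\tag{4.2}$$

*Proof.* By Lemma 3.2, the left side is at most $C_m\mathcal D(F)^{1/2}\mathcal D(\Phi)^{1/2}$. By density, we may assume that $\Phi\in C_c^\infty(\mathbb C)$. Constants in this proof may depend on $m$ and $\Phi$.

*Step 1: reducing to compact support.* Let $\mathcal B$ be the space of continuous functions on $\mathbb C$ which have integral zero and are $o(|z|^{-7/2})$ at infinity, with norm $\sup_z(1+|z|)^{7/2}|\psi(z)|$. Smooth compactly supported functions of integral zero are dense in $\mathcal B$. Each is the divergence of a smooth compactly supported vector field.

The density $\psi_\kappa$ of $\kappa_*m$ on $\mathbb C$ is a continuous $\mathcal B$-valued function of $\kappa$. Fix $\delta\in(0,1)$. Using a partition of unity on $\mathsf K$, choose smooth vector fields $V_\kappa$, jointly continuous in $(\kappa,z)$ and with a common compact support, such that
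$$\|\psi_\kappa+\operatorname{div}V_\kappa\|_{\mathcal B}\le\delta.$$
The vectors
$$\mathbf d_\kappa:=\int z\,\psi_\kappa(z)\,dz,\qquad\widetilde{\mathbf d}_\kappa:=\int V_\kappa(z)\,dz$$
then differ by $O(\delta)$.

Put $V^g(z):=V_{\kappa_g}((z-z_g)/y_g)$. The density of $g_*m$ is $y_g^{-2}\psi_{\kappa_g}((z-z_g)/y_g)$. By Lemma 3.2, replacing it by $-y_g^{-1}\operatorname{div}V^g$ changes the left side of (4.2) by $O(\delta)$. After this replacement, the left side is $\int\nabla F\cdot J_n$, where
$$J_n(z):=\frac1n\sum_{g\in B_n}V^g(z)\;y_g^{-2}\!\int\nabla\Phi\cdot V^g.$$

*Step 2: convergence of $J_n$ in $L^2$.* In this step constants may also depend on $\delta$.

A term with $y_g>1$ vanishes unless $|z_g|\le Cy_g$, and there are boundedly many such $g$ in each dyadic range of $y_g$. Integration by parts shows that each such term has $L^2$ norm $O(y_g^{-2})$. So these terms contribute $O(1/n)$ to $J_n$ in $L^2$.

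The terms with $y_g\le1$ are supported in a fixed compact set. If $V^g(z)\ne0$, then
$$y_g^{-2}\int\nabla\Phi\cdot V^g=\widetilde{\mathbf d}_{\kappa_g}\cdot\nabla\Phi(z)+O(y_g).$$
For each $z$, the sum of these errors is bounded, and by Lemma 2.1(c) there are $O(n)$ nonzero terms. Apply Lemma 4.2 to the entries of the matrix $V_\kappa(w)\otimes\widetilde{\mathbf d}_\kappa$. By bounded convergence,
$$J_n\longrightarrow\frac1{\ell\,\mathrm{vol}}\Big(\int\widetilde{\mathbf d}_\kappa\otimes\widetilde{\mathbf d}_\kappa\,d\kappa\Big)\nabla\Phi\qquad\text{in }L^2(\mathbb C).$$
Since $\delta$ is arbitrary, it remains to show that
$$\int\mathbf d_\kappa\otimes\mathbf d_\kappa\,d\kappa=2\pi\|m\|_{-1}^2\,\mathrm{Id}.\tag{4.3}$$

*Step 3: computing the constant.* Composing $\kappa$ with a rotation of $\mathbb C$ rotates $\mathbf d_\kappa$. So the matrix in (4.3) equals $\frac12\int|\mathbf d_\kappa|^2\,d\kappa$ times the identity.

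Let $\eta=\kappa^{-1}(\infty)$. Then $\kappa(z)=c_0+c_1/(z-\eta)$ with $|c_1|=1+|\eta|^2$. Let $U(\eta)=-\int\log|z-\eta|\,dm(z)$. Since $m$ has mass zero,
$$|\mathbf d_\kappa|=\Big|\int\kappa(z)\,dm(z)\Big|=(1+|\eta|^2)\,|\nabla U(\eta)|.$$
Under $d\kappa$, the point $\eta$ has density $\pi^{-1}(1+|\eta|^2)^{-2}$. Also $-\Delta U=2\pi m$, so $\mathcal D(U)=4\pi^2\|m\|_{-1}^2$. Therefore
$$\int|\mathbf d_\kappa|^2\,d\kappa=\pi^{-1}\mathcal D(U)=4\pi\|m\|_{-1}^2,$$
which proves (4.3). ∎

*Proof of Proposition 4.1.* Let $Z$ be simple random walk on $\Gamma$ started from $e$, and let $\nu_i:=\mathbb E[(Z_i)_*\omega]$. This measure has a smooth density, and $P^iv_F(g)=\int F\,d(g_*\nu_i)$.

Evaluating the first bound of (3.1) at $e$ gives $\|\nu_i-\nu\|_{-1}\le Ce^{-ci}$. The norm $\|\cdot\|_{-1}$ is Möbius invariant, so $\sigma<\infty$. Since $\nu$ is not $\Gamma$-invariant, $\sigma>0$.

By (3.1), uniformly over $\mathcal D(F)\le1$,
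$$\mathcal E_n(u_F,u_\Phi)=\frac1{2n}\sum_{s\in\mathcal S}\sum_{g\in B_n}\nabla_sP^iv_F(g)\,\nabla_sP^iv_\Phi(g)+O(e^{-ci}+n^{-1}).$$
The error $O(n^{-1})$ accounts for the edges leaving $B_n$. Apply Lemma 4.3 with $m=s_*\nu_i-\nu_i$, and then let $i\to\infty$. ∎

## 5 Convergence of the Green's operator

In this section we prove Theorem 1.3 and the following proposition, which is the main input for Section 6.

**Proposition 5.1.** *Let $h_n:B_n\to\mathbb R$ be uniformly bounded, with $\pi_n(h_n)=0$. Suppose that $h_n\pi_n\to h\mu$ weakly, for a bounded Borel function $h$. Let $w_n$ solve*
$$a_n(I-P_n)w_n=h_n,\qquad\pi_n(w_n)=0,$$
*and let $w:=Gh-\mu(Gh)$. Then $\max_{B_n}|w_n-u_w|\to0$.*

### 5.1 Compactness and proof of Theorem 1.3

**Lemma 5.2.** *Let $f_n:B_n\to\mathbb R$ satisfy $\pi_n(f_n)=0$ and $\sup_n\mathcal E_n(f_n)<\infty$. Every subsequence has a further subsequence along which, for some $F\in H^1$:*

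(i) *$\mathcal E_n(f_n,u_\Phi)\to\sigma\mathcal D(F,\Phi)$ for all $\Phi\in H^1$;*

(ii) *$\|f_n-u_F\|_{L^2(\pi_n)}\to0$, and $m_n(|f_n-u_F|>\delta)\to0$ for each $\delta>0$;*

(iii) *if the functions $a_n(I-P_n)f_n$ are uniformly bounded, then $f_n(g)\to u_F(g)$ for each $g\in\Gamma$.*

*Proof.* Constants in this proof may depend on $\sup_n\mathcal E_n(f_n)$. By (3.1), $|\mathcal E_n(f_n,u_\Phi)|\le C\mathcal D(\Phi)^{1/2}$. Weak compactness gives a subsequence and a function $F$ satisfying (i). After passing to a further subsequence and adding a constant to $F$, we may assume that $\pi_n(u_F)\to0$.

Fix $\theta$, and let $k=k_n,F_n,q_n,R_n$ be given by Proposition 3.3 for $f_n$. Then
$$E_n(f_n,u_\Phi)=E_k(u_{F_n},u_\Phi)+E_k(q_n,u_\Phi)+(E_n-E_k)(f_n,u_\Phi).$$
By Proposition 4.1, the first term is $k\sigma\mathcal D(F_n,\Phi)+o(n)$. Since $u_\Phi$ is harmonic, summation by parts shows that the second term equals
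$$\sum_{g\in S_k}\ \sum_{s:\,gs\notin B_k}q_n(g)\,\nabla_su_\Phi(g).$$
This is bounded in $n$ by (3.1) and (3.3). The third term involves $O(\theta n)$ spheres, so its absolute value is at most $Cn\sqrt\theta\,\mathcal D(\Phi)^{1/2}$.

We have $\mathcal D(F_n)\le C/\theta$ and $1-k/n\le2\theta$. So (i) gives
$$\limsup_n|\mathcal D(F_n-F,\Phi)|\le C\sqrt\theta\,\mathcal D(\Phi)^{1/2}.$$

Write $F_n-F=c_n+H_n$, where $c_n$ is constant and $u_{H_n}(e)=0$. By (3.1), the sequence $H_n$ is bounded in $H^1$. By the last display, each of its weak limit points $H$ satisfies $\mathcal D(H)\le C\theta$. Proposition 3.1 now gives
$$\limsup_n\|u_{H_n}\|_{L^4(m_n)}\le C\sqrt\theta,\qquad\limsup_n|u_{H_n}(g)|\le C|g|\sqrt\theta.$$
Consider the decomposition
$$f_n-u_F=c_n+u_{H_n}+q_n+R_n.\tag{5.1}$$
Integrating against $\pi_n$ and using (3.4) gives $\limsup_n|c_n|\le C\sqrt\theta$.

The set $\{|q_n|>\delta\}$ has $O(n)$ elements by (3.3). By Cauchy–Schwarz and the summability of $r^4$, its $\varepsilon_n$-measure is $O(n^{-1/2})$. Now (ii) follows from (3.4) and (5.1) by letting $\theta\to0$.

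Under the hypothesis of (iii), $(I-P)q_n=O(1/a_n)$ on $B_{k-1}$. With $i=k-|g|$, it follows that
$$|q_n(g)|\le|P^iq_n(g)|+O(n/a_n)\le\rho^i\|q_n\|_{\ell^2}+O(n/a_n)\longrightarrow0.$$
Since $R_n(g)=0$ for large $n$, (iii) also follows from (5.1). ∎

*Proof of Theorem 1.3.* For smooth $\Phi$, we have $\mathcal E_n(u_\Phi)\to\sigma\mathcal D(\Phi)$ and $\pi_n(u_\Phi^2)\to\mu(\Phi^2)$. By (2.1) and the min–max principle, $\limsup_na_n\lambda_{j,n}\le\lambda_j(\mu)<\infty$. By (3.6), $a_n\lambda_{1,n}\ge c$.

For the lower bound, pass to a subsequence along which $a_n\lambda_{j,n}\to\Lambda$. Let $f_n^0=1,f_n^1,\dots,f_n^j$ be orthonormal eigenfunctions. Let $F^0=1$, and let $F^1,\dots,F^j$ be the limits given by Lemma 5.2. For a unit vector $(t_i)\in\mathbb R^{j+1}$, put $f_n=\sum t_if_n^i$ and $F=\sum t_iF^i$. Expanding $\mathcal E_n(f_n-u_F)\ge0$, and using (i) and Proposition 4.1, gives
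$$\sigma\mathcal D(F)\le\liminf_n\mathcal E_n(f_n)\le2\sigma\Lambda.$$
By (ii), $\pi_n(u_F^2)\to1$.

Given $\delta>0$, approximate the $F^i$ in $H^1$ by smooth functions $\Phi^i$. By Proposition 3.1, we can arrange that $\Phi=\sum t_i\Phi^i$ satisfies $\mu(\Phi^2)\ge1-\delta$ and $\frac12\mathcal D(\Phi)\le\Lambda+\delta$ for all unit vectors $(t_i)$. Hence $\lambda_j(\mu)\le\Lambda$. ∎

### 5.2 Proof of Proposition 5.1

*Step 1: convergence in measure and at fixed vertices.* By (2.1), for every $f:B_n\to\mathbb R$,
$$\mathcal E_n(w_n,f)=2\sigma\,\pi_n(h_nf).\tag{5.2}$$
Taking $f=w_n$ and using (3.6) shows that $\mathcal E_n(w_n)$ is bounded.

Let $F$ be a subsequential limit as in Lemma 5.2. Taking $f=u_\Phi$ with $\Phi$ smooth gives $\mathcal D(F,\Phi)=2\mu(h\Phi)$. So $F-Gh$ is constant, and in particular $F$ is continuous. Since $\mu(F)=\lim\pi_n(u_F)=0$, we get $F=w$. Hence (ii) and (iii) of Lemma 5.2 hold for $w_n$ along the whole sequence, with $F=w$.

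*Step 2: an energy estimate for level sets.* Fix $\delta>0$. Since $u_w$ is continuous on $\overline\Gamma$, there is a function $\varphi$ on $\overline\Gamma$, Lipschitz for the Euclidean metric, with
$$u_w+\delta\le\varphi\le u_w+2\delta.$$
From now on constants may depend on $\varphi$ and on $\sup_n\|h_n\|_\infty$. For $t\ge0$, let $U_t:=\{g\in B_n:w_n(g)-\varphi(g)>t\}$. By Step 1 and the summability of $r^4$,
$$b_0:=m_n(U_0)\to0,\qquad\eta:=\Big(\sum_{g\in U_0}r(g)^4\Big)^{1/2}\to0\qquad\text{as }n\to\infty.\tag{5.3}$$
Take $n$ large enough that $b_0\le1/2$, and let $f=(w_n-\varphi-t)_+$. This function vanishes on a set of $\pi_n$-measure at least $1/2$. So (3.6) gives
$$\pi_n(f)\le\|f\|_{L^2(\pi_n)}\le C\mathcal E_n(f)^{1/2}.\tag{5.4}$$
Every edge on which $f$ is nonconstant has an endpoint $g\in U_t$, and $\varphi$ changes by at most $Cr(g)$ along that edge. By (5.2), (5.4) and Cauchy–Schwarz,
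$$\mathcal E_n(f)\le\mathcal E_n(w_n-\varphi,f)\le C\mathcal E_n(f)^{1/2}\big(\pi_n(U_t)^{1/2}+\varepsilon_n(U_t)^{1/2}\big).$$
Therefore $\mathcal E_n(f)\le Cm_n(U_t)$.

*Step 3: halving the measure of a level set.* Suppose that $m_n(U_t)\le b$. By Corollary 3.4 and (5.4), we can write $f=f'+q$ with
$$\|f'\|_{L^4(m_n)}+\|q\|_{L^4(\pi_n)}\le C\sqrt b,\qquad\|q\|_{\ell^2}^2\le Cnb.$$
For $\tau>0$, let $Q:=\{g\in U_0:|q(g)|\ge\tau/2\}$. Then $|Q|\le Cnb/\tau^2$. Since $f>\tau$ on $U_{t+\tau}$,
$$m_n(U_{t+\tau})\le\frac{Cb^2}{\tau^4}+\varepsilon_n(Q).$$
There are two bounds for the last term. It vanishes if $\tau^2>Cnb$, because $Q$ is then empty. In every case, Cauchy–Schwarz gives
$$\varepsilon_n(Q)\le\frac\eta n\,|Q|^{1/2}\le\frac{C\eta\,b}{\tau\sqrt{nb}}.$$
It follows that $m_n(U_{t+\tau(b)})\le b/2$, where for a large constant $C'$,
$$\tau(b):=C'\Big(b^{1/4}+\min\Big\{\sqrt{nb},\ \frac\eta{\sqrt{nb}}\Big\}\Big).$$

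*Step 4: iteration.* If $U_0$ is nonempty, apply Step 3 repeatedly, starting from $t=0$ and $b=b_0$. We find that $U_t$ is empty for
$$t=\sum_{i\ge0}\tau(2^{-i}b_0)\le C\big(b_0^{1/4}+\eta^{1/2}\big).$$
By (5.3), $\limsup_n\max_{B_n}(w_n-u_w)\le2\delta$. The same argument applies to $-w_n$, and $\delta$ is arbitrary. ∎

## 6 Tightness and identification of the limit

Write $\mathbb P_x$ for the law of $X^n$ started from $x$. In the setting of Proposition 5.1,
$$w_n(X_j^n)+a_n^{-1}\sum_{i<j}h_n(X_i^n)\quad\text{is a martingale.}\tag{6.1}$$
If $h\in C(\mathbb S)$ and $\mu(h)=0$, the proposition applies with $h_n=u_h-\pi_n(u_h)$.

We first show that the walk cannot move far in a short time when it starts near $\mathbb S$.

**Lemma 6.1.** *For all $\beta,\eta>0$ there is $\delta>0$ such that, for all large $n$ and all $x\in B_n$ with $r(x)\le\delta$,*
$$\mathbb P_x\Big[\max_{j\le\delta a_n}\|X_j^n-x\|>\beta\Big]\le\eta.$$

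*Proof.* Let $u:\overline\Gamma\to\mathbb R^3$ be the harmonic extension of the inclusion $\mathbb S\to\mathbb R^3$. It is continuous, and $\|u\|<1$ on $\Gamma$ because $\nu$ is not a point mass. So for $\xi\in\mathbb S$ and $y\in\overline\Gamma$, the quantity $1-\xi\cdot u(y)$ is nonnegative and vanishes only when $y=\xi$. By compactness, there is $c_\beta>0$ such that
$$1-\xi\cdot u(y)\ge c_\beta\quad\text{whenever }\|y-\xi\|\ge\beta/2.$$

Fix $\eta'>0$. By Lemma 2.3, we can approximate each coordinate function on $\mathbb S$ uniformly by a function $Gh+\mathrm{const}$ with $h$ continuous. Proposition 5.1 and (6.1) then give a constant $C(\eta')$ such that, for large $n$,
$$\|\mathbb E_x[u(X^n_\tau)]-u(x)\|\le\eta'+C(\eta')\delta$$
for all $x$ and all stopping times $\tau\le\delta a_n$.

Let $\xi=x/\|x\|$. Let $\tau$ be the minimum of $\lfloor\delta a_n\rfloor$ and the first time at which $\|X_j^n-x\|>\beta$. If $\delta\le\beta/2$, the probability in the statement is at most
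$$c_\beta^{-1}\,\mathbb E_x[1-\xi\cdot u(X^n_\tau)]\le c_\beta^{-1}\big(1-\xi\cdot u(x)+\eta'+C(\eta')\delta\big).$$
Choose $\eta'$ small and then $\delta$ small, using the uniform continuity of $u$. ∎

**Lemma 6.2.** *Let $x_n\to\xi\in\mathbb S$. For fixed $k$ and $T$, the $\mathbb P_{x_n}$-probability that $X^n$ visits $B_k$ by time $Ta_n$ tends to zero.*

*Proof.* Let $H_n(x)$ be this probability for the walk started from $x$. By stationarity,
$$\pi_n(H_n)\le(Ta_n+1)\,\pi_n(B_k)=O(1/n).$$
Apply Proposition 5.1 with $h_n=H_n-\pi_n(H_n)$ and $h=0$. By (6.1), for each $\delta>0$,
$$\max_{x\in B_n}\frac1{\lfloor\delta a_n\rfloor}\sum_{i<\lfloor\delta a_n\rfloor}\mathbb E_x[H_n(X_i^n)]\longrightarrow0.$$
Each term of the sum is at least the probability of a visit to $B_k$ during $[\delta a_n,Ta_n]$. So that probability tends to zero. By Lemma 6.1, the probability of a visit before time $\delta a_n$ is as small as we like when $\delta$ is small and $n$ is large. ∎

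*Proof of Theorem 1.2.* By Lemma 6.2, $\max_{j\le Ta_n}r(X_j^n)\to0$ in probability. Together with the strong Markov property and Lemma 6.1, this verifies Aldous's tightness criterion. It also shows that every subsequential limit takes values in $\mathbb S$. Each such limit starts from $\xi$.

Let $h\in C(\mathbb S)$ with $\mu(h)=0$, and take $h_n=u_h-\pi_n(u_h)$. Both $w_n-u_w$ and $h_n-u_h$ tend to zero uniformly. The martingales (6.1) are uniformly bounded on bounded intervals of rescaled time. Therefore (2.6) is a martingale for every subsequential limit. By Lemma 2.3, the limit is $Y$. ∎

## Appendix A

### A.1 Basic estimates for the limiting measure

*Proof of Lemma 1.1. Step 1: convergence.* We use a standard automaton argument; compare [CF10]. The words chosen in Section 2.2 are the labels of the paths from an initial vertex in a finite directed graph [Can84, ECH+92]. Since $\Gamma$ has finitely many cone types, we can choose this graph so that the final vertex $i(g)$ of the path for $g$ determines the number
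$$d_{i(g)}:=\#\{s\in\mathcal S:|gs|\le|g|\}.$$
Discard the unreachable vertices, and let $M$ be the adjacency matrix.

By (2.2), $M$ has spectral radius $e^\alpha$ and the matrices $e^{-\alpha j}M^j$ are bounded. By the Perron–Frobenius theorem, its eigenvalues of modulus $e^\alpha$ are $e^\alpha$ times roots of unity. Boundedness rules out nontrivial Jordan blocks for these eigenvalues. So there is $p$ such that $e^{-\alpha j}M^j$ converges along each residue class modulo $p$.

For $|h|\le n$,
$$2N_n\,\pi_n(T(h))=|\mathcal S|\sum_{j<n-|h|}(M^j\mathbf 1)_{i(h)}+(M^{n-|h|}d)_{i(h)}.$$
After multiplication by $e^{-\alpha n}$, this converges along each residue class. For $h=e$ the limit is positive, so $\pi_n(T(h))$ converges for every $h$. The sets $T(h)$, $h\in S_j$, partition $\Gamma\setminus B_{j-1}$ and have Euclidean diameter at most $Ce^{-cj}$. Hence $\pi_n$ converges weakly to a probability measure $\mu$ on $\mathbb S$.

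*Step 2: shadows.* We claim that for each sufficiently large $A$,
$$\mu(O_A(g))\asymp e^{-\alpha|g|},\tag{A.1}$$
with constants depending on $A$.

By Lemma 2.1(b), each $h\in B_n$ with $\|h-g\|<(A+1)r(g)$ satisfies $|g^{-1}h|\le n-|g|+C(A)$. With (2.2), this gives the upper bound.

For the lower bound, fix an integer $L$ and consider $h\in B_{n-|g|}$. Suppose that $|gh|<|g|+|h|-2L$. By hyperbolicity, the geodesic from $e$ to $h$ then passes within bounded distance of the $L$th vertex of a fixed geodesic from $e$ to $g^{-1}$. By (2.2), this happens for at most half of the elements $h$ if $L$ is large. For each remaining $h$, the geodesic from $e$ to $gh\in B_n$ passes within distance $L+C$ of $g$. So $\|gh-g\|\le Ar(g)$ for large $A$. Letting $n\to\infty$ proves (A.1).

Finally, let $\xi\in\mathbb S$ and $0<t\le2$. Along a word geodesic ray to $\xi$, choose $g$ with $r(g)\asymp t$ such that $O_A(g)$ lies in the cap of radius $t$ about $\xi$. The cap of radius $2t$ lies in $O_{A'}(g)$ for a constant $A'$. So (A.1) implies that $\mu$ is doubling. ∎

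### A.2 The time-changed Brownian motion

*Proof of Lemma 2.3.* Let $D(\xi,t)$ be the cap of radius $t$ about $\xi$. A doubling measure on $\mathbb S$ has full support and satisfies
$$\mu(D(\xi,t'))\le C(t'/t)^c\,\mu(D(\xi,t)),\qquad0<t'\le t\le2.\tag{A.2}$$
In particular $Gh$ is Hölder continuous, with Hölder norm at most $C\|h\|_\infty$.

The logarithmic potential of $\mu$ is bounded, so $\mathsf A$ is defined from every starting point [FOT11, Chapter 5]. If $p_s$ is the heat kernel of $W$, then
$$\mathbb E_\xi\int_0^th(W_s)\,d\mathsf A_s=\int_0^t\!\!\int p_s(\xi,\zeta)h(\zeta)\,d\mu(\zeta)\,ds.$$
When $\mu(h)=0$, the right side equals $Gh(\xi)-\mathbb E_\xi[Gh(W_t)]$. Thus $Gh(W_t)+\int_0^th(W_s)\,d\mathsf A_s$ is a martingale.

For small $t$, let $Z$ be the amount by which $\mathsf A$ increases while $W$ is in $D(\xi,t)$, before $W$ leaves $D(\xi,2t)$. By (A.2), doubling, and the logarithmic bounds for the Green's function of a cap,
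$$\mathbb E_\xi[Z]\ge c\,\mu(D(\xi,t)),\qquad\sup_\zeta\mathbb E_\zeta[Z]\le C\mu(D(\xi,t)).$$
The Markov property gives $\mathbb E_\xi[Z^2]\le2(\sup_\zeta\mathbb E_\zeta[Z])^2$. So $\mathbb P_\xi[Z>0]\ge c$, uniformly in $t$. By Blumenthal's zero–one law, $\mathsf A$ becomes positive immediately. The Markov property at rational times shows that it is strictly increasing, and $\mathsf A_\infty=\infty$ by recurrence. Hence $Y$ is continuous and starts from $\xi$. By optional stopping, (2.6) is a martingale.

Fix $\beta>0$. The map
$$h\mapsto h+\beta\big(Gh-\mu(Gh)\big)$$
on $\{h\in C(\mathbb S):\mu(h)=0\}$ is a compact perturbation of the identity. It is injective, because $\int h\,Gh\,d\mu\ge0$ and $\mu$ has full support. So it is surjective. Thus every $f\in C(\mathbb S)$ can be written as $f=\beta w+h$ with $w=Gh+\mathrm{const}$. Any càdlàg solution $Y'$ of the martingale problem then satisfies
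$$\mathbb E\int_0^\infty e^{-\beta t}f(Y'_t)\,dt=\mathbb E[w(Y'_0)].\tag{A.3}$$
So the initial law determines the one-dimensional distributions. By [EK86, Section 4.4], it determines the law of the process.

Finally, apply (A.3) to $Y$ and let $\beta\to\infty$. Then $\beta w\to f$ boundedly and pointwise. So the functions $Gh+\mathrm{const}$ form a weakly dense subspace of $C(\mathbb S)$, which is dense by the Hahn–Banach theorem. ∎
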